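\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\A{\mathbb A}
\def\GL{\mathrm{GL}}\def\Sym{\mathrm{Sym}}\def\Res{\mathrm{Res}}\def\Ind{\mathrm{Ind}}
\def\Aut{\mathrm{Aut}}\def\Gal{\mathrm{Gal}}
\def\W{\mathcal W}\def\M{\mathcal M}\def\g{{}^\gamma}

\title[Eisenstein cohomology and Deligne's conjecture]{Eisenstein cohomology and Deligne's conjecture for Rankin--Selberg $L$-functions over solvable extensions of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deligne's conjecture is proved, at every critical point and with the predicted field of rationality, for $\Sym^af\otimes\Sym^bg\otimes\chi$. Here $f$ and $g$ are newforms of weight at least $3$, and $\chi$ is any algebraic Hecke character of a solvable extension of a CM field. The main tool is a reciprocity law for the modular symbol of two Eisenstein classes on $\GL_{N+1}\times\GL_N$.
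\end{abstract}

\maketitle

\begin{center}{\bf Introduction}\end{center}

This article proves Deligne's conjecture \cite{De} for a large family of Rankin--Selberg $L$-functions over totally imaginary fields which need not be CM. Raghuram \cite{Ra} showed that over any totally imaginary field the quotient of two consecutive critical values of a completed cohomological Rankin--Selberg $L$-function is algebraic, and obeys the expected reciprocity law. In such a quotient the transcendental part of Deligne's period cancels. Our purpose is to identify the individual values.

Call $F'/F$ a \emph{cyclic tower} if it is a succession of cyclic extensions. Every solvable Galois extension is one. Write $M(f)$ for the motive of a newform $f$ \cite{Sc}, and $M(\chi)$ for that of an algebraic Hecke character $\chi$. All $L$-functions are taken without archimedean factors.

\begin{thmA}
Let $F$ be a cyclic tower over a CM field, and let $\chi$ be an algebraic Hecke character of $F$.
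\begin{enumerate}
\item[(i)] Let $f,g$ be newforms of weights at least $3$, of any levels and characters, and let $a,b\ge0$. Let $E$ be a field of coefficients for
$$X=\Res_{F/\Q}\big(\Sym^aM(f)\otimes\Sym^bM(g)\otimes M(\chi)\big).$$
Then for every critical integer $m$ of $X$, including the central one,
$$L(m,X)\in E\cdot c^+(X(m))\quad\text{in }E\otimes\C .$$
\item[(ii)] Let $Y,Y'$ be tensor products of any number of symmetric powers of motives of non-CM newforms. Suppose that for each of them the Hodge exponents, counted with multiplicity, differ pairwise by at least $2$. Then the same conclusion holds for $\Res_{F/\Q}(Y\otimes Y'\otimes M(\chi))$ at every non-central critical integer.
\end{enumerate}
\end{thmA}

No self-duality or non-vanishing is assumed, and the infinity type of $\chi$ is arbitrary. The Hodge numbers of $X$ can be as large as one likes. For $\chi$ of finite order, the theorem gives Deligne's conjecture over $\Q$ for twists by the Artin representation $\Ind_F^\Q\chi$.

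The method also applies to representations for which no motive is known. We normalize cohomological representations so that their critical points are integers (Sect.~\ref{ss:types}).

\begin{thmB}
Let $F$ be any number field containing a CM field. Let $\pi,\pi'$ be cohomological cuspidal representations of $\GL_n/F$ and $\GL_{n'}/F$ whose coefficient systems have regular highest weights. Let $m$ be critical for $L(s,\pi\times\pi')$, and let $\gamma\in\Aut(\C)$.
\begin{enumerate}
\item[(i)] If $L(m,\pi\times\pi')=0$, then $L(m,\g\pi\times\g\pi')=0$. This holds even if $m$ is the only critical point.
\item[(ii)] Let $\rho$ be a $d$-dimensional sum of representations induced from finite order characters of cyclic towers over $F$. If $m$ is at distance at least $1$ from the centre, then $\gamma$ carries
$$\frac{L(m,\pi\times\pi'\otimes\rho)}{L(m,\pi\times\pi')^{d-1}\,L(m,\pi\times\pi'\otimes\det\rho)}$$
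to the same expression for $\g\pi,\g\pi',\g\rho$.
\end{enumerate}
\end{thmB}

For the proofs, a combinatorial lemma enlarges $\pi$ and $\pi'$ by Hecke characters to an interlacing pair on $\GL_{N+1}\times\GL_N$. Both members of this pair are in general Eisenstein, so their cup product cannot be integrated as it stands. We show that a Hecke operator of the \emph{smaller} group gives the first class a compactly supported restriction. A Manin--Drinfeld principle then shows that the integral does not depend on the lift to compact supports. The resulting reciprocity law (Thm.~\ref{thm:symbol}) implies that any failure of Deligne's conjecture for a tensor product splits into contributions of the two factors. That is enough to carry the conjecture from $\Q(i)$ to all CM fields, up cyclic towers, and from $M(f)$ to its symmetric powers.

The closest earlier results are the following. For $a=b=0$, Theorem A is due to Blasius \cite{Bl1} for CM fields, and in general to Kufner \cite{Ku}, who builds on Kings--Sprang \cite{KS}. We use this case. Chen \cite{Ch} proved Deligne's conjecture over $\Q$ for $\Sym^af$ in weight at least $5$, and for tensor products of newforms under conditions on the weights and levels. The use of cross-ratios, the comparison with CM forms and the Clebsch--Gordan induction all come from his paper. Over CM fields, Grobner--Harris--Lin \cite{GHL} and subsequent work treat conjugate self-dual representations under regularity conditions. Barrera Salazar--Guerberoff \cite{BG} treat certain Hecke twists of potentially automorphic motives by Brauer induction. Bouganis--Dokchitser \cite{BD} treat Artin twists of elliptic curves from Kummer extensions. Theorem B(ii) is an instance of Blasius's predictions on twisting \cite{Bl3}, and is a higher rank analogue of Harder's period relation for Hecke characters \cite{HS}.

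Placing an Eisenstein class on one side of a modular symbol goes back to Mahnkopf \cite{Ma}. In \cite{Ma,Ch,JLLS} the other side is cuspidal. The analytic theory with two Eisenstein series is due to Ichino--Yamana \cite{IY}, and our adapted parabolic subgroups are theirs. The archimedean non-vanishing that we need is a theorem of Jin--Liu--Sun \cite{JLS}.

Two limitations should be noted. Weight $2$ is excluded, because the auxiliary $L$-values in Lem.~\ref{lem:comb} would then be central. Fields without a CM subfield are excluded, because they have too few Hecke characters.

\smallskip
{\small\emph{Suggestions to the reader.} Sect.~\ref{sec:main} uses Sect.~\ref{sec:coh} and Sect.~\ref{sec:symbol} only through the statement of Thm.~\ref{thm:symbol}.}

\section{\bf Preliminaries}

\subsection{The base field}
Throughout, $F$ is a number field containing a CM field, $F_1$ is its largest CM subfield, and $r=[F:\Q]/2$. A \emph{character} means an algebraic Hecke character. We fix $\gamma\in\Aut(\C)$ once and for all, and every constant is allowed to depend on it.

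\subsection{Types}\label{ss:types}
Let $\pi=\pi_1\boxplus\dots\boxplus\pi_k$ be an isobaric representation of $\GL_n(\A_F)$ with cuspidal constituents $\pi_i$. We assume that at each embedding $\tau:F\to\C$ its archimedean parameter is $\bigoplus_jz^{-p_j}\bar z^{-q_j}$ with $p_j,q_j\in\Z$. The multisets $\{(p_j,q_j)\}$, as $\tau$ varies, form the \emph{type} of $\pi$. Passing from $\tau$ to $\bar\tau$ exchanges $p$ and $q$. We call $\pi$
\begin{itemize}
\item \emph{ordered} if at every $\tau$ one can arrange $p_1>\dots>p_n$ and $q_1<\dots<q_n$;
\item \emph{pure of weight $w$} if $p_j+q_j=w$ for all $j$ and $\tau$;
\item \emph{wide} if it is pure and $p_j-p_{j+1}\ge2$ for all $j$ and $\tau$.
\end{itemize}
The representations in Theorem B are the wide cuspidal ones.

Let $\pi$ be ordered, and let $n_i$ be the rank of $\pi_i$. Then $\pi_i|\cdot|^{(n_i-1)/2}$ is cohomological. By \cite{Cl}, each $\pi_i$ is pure and has a cuspidal conjugate $\g\pi_i$, whose Satake parameters are the $\gamma$-conjugates of those of $\pi_i$. Put $\g\pi=\boxplus\,\g\pi_i$. Its type at $\tau$ is the type of $\pi$ at $\gamma^{-1}\tau$.

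The type at $\tau$ depends only on $\tau|_{F_1}$ \cite[Sect.~2.3]{Ra}. Conversely, there is a character with any given weight and any given values of $p$ on a CM type of $F_1$. So for each wide $\pi$ there is a sum of characters of the same type.

\section{\bf The cohomology of $\GL_n$ in the bottom degree}\label{sec:coh}

Let $G=\GL_n/F$. Let $C_\infty$ be the standard maximal compact subgroup of $G(F_\infty)$, put $K_\infty=C_\infty\R_{>0}$, and let $S_n(K)=G(F)\backslash G(\A_F)/K_\infty K$. When the level $K$ is omitted we take the limit over $K$.

Let $\pi$ be ordered, and put $\Pi=\pi|\cdot|^j=\boxplus\,\Pi_i$ with $j\in\frac{n-1}2+\Z$. Number the $\Pi_i$ so that their real exponents weakly decrease. Let $I(\Pi)=\Ind_P^G(\bigotimes\Pi_i)$, with normalized induction.

The representation $\Pi_\infty=I(\Pi)_\infty$ is an irreducible principal series, because $p_i-p_j$ and $q_i-q_j$ have opposite signs. It depends only on the type and on $j$. By Delorme's lemma it has cohomology with coefficients in a unique irreducible algebraic representation $\M$. The lowest degree that occurs is $b_n=rn(n-1)/2$, and in this degree the cohomology is a line \cite[Sect.~1.1]{JLS}.

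Fix a nontrivial character $\psi$ of $F\backslash\A_F$. Write $\W(\Pi_\infty)$ and $\W(\Pi_f)$ for the Whittaker models of $I(\Pi)_\infty$ and $I(\Pi)_f$. For each isomorphism class $\Pi_\infty$, fix a generator of $H^{b_n}(\mathfrak g,K_\infty;\W(\Pi_\infty)\otimes\M)$. The \emph{$\Pi$-part} of a Hecke module is the generalized eigenspace for the eigenvalues of $\Pi$ at almost all places.

\begin{prop}\label{prop:eis}
\begin{enumerate}
\item[(a)] The Eisenstein series attached to $I(\Pi)$ are holomorphic at the point defining $\Pi$. The Whittaker coefficient maps the space of their values isomorphically onto $\W(\Pi_\infty)\otimes\W(\Pi_f)$.
\item[(b)] The resulting map $W\mapsto[W]$ is an isomorphism from $\W(\Pi_f)$ onto the $\Pi$-part of $H^{b_n}(S_n,\M)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The integers $p_j-q_j$ are distinct, so no $\Pi_i$ is a twist of another by a power of the norm. Hence the completed functions $\Lambda(s,\Pi_i\times\Pi_j^\vee)$ with $i<j$ are entire. They do not vanish at $s=1$, by our numbering.

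The local exponents of a unitary cuspidal representation lie in $(-\frac12,\frac12)$ \cite{JS1}. So at any place, two inducing segments which stand in the wrong order have exponents differing by less than $1$. Such segments are not linked. It follows that each local component of $I(\Pi)$ is a standard module, and that the normalized intertwining operators are holomorphic \cite[Sect.~I]{MW1}. All constant terms are therefore holomorphic, and so are the Eisenstein series.

The Whittaker coefficient is a product of local Jacquet integrals, divided by the finite nonzero number $\prod_{i<j}L^S(1,\Pi_i\times\Pi_j^\vee)$ \cite{Sha}. A standard module embeds in its Whittaker model \cite{JS2}. This proves (a).

(b) By \cite{Fr,FS}, $H^\bullet(S_n,\M)$ is the $(\mathfrak g,K_\infty)$-cohomology of the space of automorphic forms, and it decomposes according to cuspidal support. By \cite{JS1}, the $\Pi$-part comes from the single summand spanned by the derivatives of our Eisenstein series. Since the $\Pi_i$ are inequivalent up to norm twists, the constant term along $P$ recovers a section from its Eisenstein series. Thus this summand is $\Ind_P^G(\bigotimes\Pi_i\otimes\C[\mathfrak a])$, where $\mathfrak a=\mathfrak a_P^G$ acts on polynomials by translation.

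Apply \cite[III.3.3]{BW}. The cohomology of $I(\Pi)$ has the form $\mathcal H\otimes H^\bullet(\mathfrak a,\C)$, and that of the summand is $\mathcal H\otimes H^\bullet(\mathfrak a,\C[\mathfrak a])$ with the same graded module $\mathcal H$. The second factor of the latter is $\C$, in degree zero. So the inclusion of $I(\Pi)$ induces an isomorphism in the lowest degree.
\end{proof}

Choose a diagonal matrix $t\in\GL_n(\hat\Z)$ such that $\gamma(\psi(tut^{-1}))=\psi(u)$ for upper unipotent $u$ in $G(\A_{F,f})$. As in \cite{RS}, the formula $(\g W)(g)=\gamma(W(tg))$ defines a $\gamma$-linear isomorphism $\W(\Pi_f)\to\W(\g\Pi_f)$. The automorphism $\gamma$ also acts on sheaf cohomology, and carries the $\Pi$-part to the $\g\Pi$-part. The endomorphisms of $\W(\Pi_f)$ are scalars, by uniqueness of Whittaker functionals. Hence there is $e(\Pi)\in\C^\times$ such that
\begin{equation}\label{eq:e}
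\gamma[W]=e(\Pi)\,[\g W]\qquad\text{for all }W\in\W(\Pi_f).
\end{equation}

\section{\bf The critical set and a combinatorial lemma}

\subsection{Critical pairs}
After a twist by a power of the norm, it suffices to consider the point $s=0$. Let $\pi,\pi'$ be ordered. The point $0$ is critical for $L(s,\pi\times\pi')$ if and only if exactly one of $p_i+p'_j$ and $q_i+q'_j$ is negative, for all $i,j,\tau$. We then call the pair \emph{critical}. A pair which is pure of weights $w,w'$ is \emph{central} if $w+w'=-1$.

For a critical pair, no constituent of $\pi'$ is dual to a norm twist of a constituent of $\pi$. So $L(0,\pi\times\pi')$ is finite. Moreover,
\begin{equation}\label{eq:nonzero}
L(0,\pi\times\pi')\neq0\quad\text{for a pure, critical, non-central pair.}
\end{equation}
Indeed, in the unitary normalization the point is $-(w+w')/2$, which is $\ge1$ or $\le0$. So \eqref{eq:nonzero} follows from non-vanishing on $\mathrm{Re}(s)\ge1$ and the functional equation.

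It helps to draw the types in the plane. At an embedding $\tau$, attach to $\pi$ the \emph{left points} $(p_i,-q_i)\in\Z^2$. Attach to $\pi'$ the \emph{right points} $(-p'_j-\frac12,\,q'_j+\frac12)\in(\frac12+\Z)^2$. Write $x>y$ if both coordinates of $x$ exceed those of $y$. The pair is critical exactly when, at each $\tau$, all these points together form a chain.

Call the line $x_1-x_2=c$ the \emph{diagonal $c$}. For a pure pair, the left points lie on the diagonal $w$ and the right points on the diagonal $w^*=-w'-1$. The pair is central exactly when these diagonals coincide.

We say that ordered representations of ranks $N+1$ and $N$ \emph{interlace} if they form a critical pair and the left and right points alternate at every $\tau$.

\subsection{The combinatorial lemma}

\begin{lemma}\label{lem:comb}
Let $(\pi,\pi')$ be a critical pair of wide representations. There are pure sums of characters $A,B,\pi^\natural,\pi'^\natural$, whose types depend only on those of $\pi$ and $\pi'$, with the following properties.
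\begin{enumerate}
\item[(a)] The representations $\pi\boxplus A$ and $\pi'\boxplus B$ interlace. None of $(\pi,B)$, $(A,\pi')$, $(A,B)$ is central.
\item[(b)] The pairs $(\pi\boxplus A,\pi'^\natural\boxplus B)$ and $(\pi^\natural\boxplus A,\pi'\boxplus B)$ also interlace. Neither $(\pi,\pi'^\natural)$ nor $(\pi^\natural,\pi')$ is central.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to work at the embeddings in a CM type of $F_1$, since complex conjugation acts on the plane by the order-reversing map $(x_1,x_2)\mapsto(-x_2,-x_1)$.

(a) Choose $c_B\in\{w\pm1\}$ and $c_A\in\{w^*\pm1\}$ with $c_A\ne c_B$. In the central case take $c_A=w+1$ and $c_B=w-1$.

Suppose that $x>x'$ are consecutive in the chain and are both left points. Then $x-x'=(h,h)$ with $h\ge2$. So $x'+(\frac32,\frac12)$ and $x'+(\frac12,\frac32)$ both lie between them. Insert the one on the diagonal $c_B$. In the same way, insert a left point on the diagonal $c_A$ between any two consecutive right points.

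The chain now alternates. Prolong it at both ends by distant points on the diagonals $c_A$ and $c_B$, so that it begins and ends with a left point and has the same length at every embedding. The number of new points of each kind is then independent of the embedding. Let $A$ and $B$ be sums of characters with these left and right points.

(b) In the non-central case, give $\pi^\natural,\pi'^\natural$ the types of $\pi,\pi'$. In the central case, let $y$ be a point of $\pi'$, with neighbours $x>y>x'$ in the completed chain. We claim that $y+(1,0)$ or $y-(0,1)$ still lies between $x$ and $x'$. If $x$ is on the diagonal $w+1$, then $x_1\ge y_1+\frac32$, and the first point does. If $x'$ is on that diagonal, then $x'_2\le y_2-\frac32$, and the second does. Otherwise $x$ and $x'$ both belong to $\pi$, and the claim holds because $\pi$ is wide.

The new points lie on the diagonal $w+1$ and define the type of $\pi'^\natural$. The same argument moves the points of $\pi$ to the diagonal $w-1$, and this defines $\pi^\natural$.
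\end{proof}

\section{\bf The modular symbol of two Eisenstein classes}\label{sec:symbol}

\subsection{Statement}
In this section $\pi$ and $\pi'$ interlace and have ranks $N+1$ and $N$. Let $G=\GL_{N+1}$, and embed $H=\GL_N$ in its upper left corner. Put $\Pi=\pi|\cdot|^{N/2}$ and $\Sigma=\pi'|\cdot|^{-(N+1)/2}$, so that $L(\frac12,\Pi\times\Sigma)=L(0,\pi\times\pi')$.

We use $\psi$ for $\Pi$ and $\psi^{-1}$ for $\Sigma$. In \eqref{eq:e} we use one and the same matrix $t\in H(\hat\Z)$ for both groups. Write $e_1(\pi)=e(\Pi)$ and $e_2(\pi')=e(\Sigma)$. Consider the following condition.

\smallskip
$(*)$ \emph{There is a finite place $v$, at which $\pi,\pi',\psi$ are unramified, with this property. For no cuspidal constituent $\pi_i$ of $\pi$ is the multiset of Satake parameters of $\pi_{i,v}$, or $q_v$ times this multiset, contained in the multiset of Satake parameters of $\pi_v'^\vee$.}
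\smallskip

\noindent Here $q_v$ is the order of the residue field. The condition is preserved by $\gamma$.

\begin{thm}\label{thm:symbol}
Assume $(*)$. There is $C\in\C^\times$, depending only on the types of $\pi$ and $\pi'$, such that
$$\gamma\big(L(0,\pi\times\pi')\big)=C\,e_1(\pi)\,e_2(\pi')\,L(0,\g\pi\times\g\pi').$$
\end{thm}

\subsection{A partial compactification}
Fix a neat level $K=K_vK^v$ and put $S=S_{N+1}(K)$. Let $\partial_P$ be the stratum of the Borel--Serre boundary of $S$ attached to a proper standard parabolic subgroup $P$.

Call a flag in $F_v^{N+1}$ \emph{adapted} if each of its members lies in $F_v^N$ or contains the last basis vector. The adapted flags form a closed subset $Z_P$ of $P(F_v)\backslash G(F_v)$, which is a finite disjoint union of closed $H(F_v)$-orbits. Each orbit contains a coordinate flag whose stabilizer $Q$ contains the standard Borel subgroup of $H$. We call these $Q$ adapted as well. One block of the Levi subgroup of $Q$ involves the last basis vector. The other blocks lie in $H$, and we call them \emph{outer}. There is at least one outer block.

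The component at $v$ gives a locally constant map $\partial_P\to P(F_v)\backslash G(F_v)/K_v$. Let $U_P$ be the preimage of $Z_PK_v$, and let $U=\bigcup_PU_P$. Any subflag of an adapted flag is adapted, so $U$ is open in the boundary. The Hecke correspondences of $G$ away from $v$ preserve $U$. The group $H(F_v)$ acts on the limits over $K_v$ of $H^\bullet(U,\M)$ and of $H^\bullet(S\cup U,U;\M)$.

For $K'\subset K\cap H(\A_{F,f})$, let $\mathcal X=H(F)\backslash H(\A_F)/C_\infty K'$, where $C_\infty$ now refers to $H$. This is an oriented manifold of dimension $rN^2=b_{N+1}+b_N$. It maps to $S_N$, and it maps properly to $S$.

\emph{The closure of the image of $\mathcal X$ lies in $S\cup U$.} To see this, cut a Siegel set of $H$ into $N+1$ pieces according to the position of $1$ among the absolute values of the diagonal entries. Each piece lies in a Siegel set of $G$ for an adapted Borel subgroup. Its limit points therefore lie on faces belonging to adapted $Q$, and their $v$-components lie in $H(F_v)$.

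Consequently a class in $H^\bullet(S\cup U,U;\M)$ pulls back to a compactly supported class on $\mathcal X$. Let $\M'$ be the coefficient system of $\Sigma$. Interlacing is exactly the branching condition for a nonzero $H$-invariant form on $\M\otimes\M'$ to exist. Fix such a form for each pair of types. Integration over $\mathcal X$, multiplied by the volume of $K'$ for a rational Haar measure, gives a pairing
$$\langle\ ,\ \rangle:H^{b_{N+1}}(S\cup U,U;\M)\times H^{b_N}(S_N,\M')\to\C .$$
It is $H(F_v)$-invariant in the limit over $K_v$. It is defined topologically, so it commutes with $\gamma$ up to a nonzero constant depending only on the types.

\subsection{A Manin--Drinfeld principle}
In the variety of Satake parameters of $H(F_v)$, let $\mathcal Z$ be the closed set of multisets which contain the parameters of $\Pi_{i,v}|\cdot|^{1/2}$ or of $\Pi_{i,v}|\cdot|^{-1/2}$, for some $i$. Condition $(*)$ says that $\Sigma_v^\vee\notin\mathcal Z$. Choose a spherical Hecke operator $T$ of $H(F_v)$ whose Satake transform vanishes on $\mathcal Z$ and not at $\Sigma_v^\vee$.

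\begin{lemma}\label{lem:nilp}
Let $Q$ be adapted, and let $V$ be a smooth representation of its Levi subgroup over $F_v$. Suppose that the spherical Hecke algebra of some outer block acts locally finitely, with the eigenvalues of nonempty sums of the $\Pi_{i,v}$. Let $J$ be the space of restrictions to $Q(F_v)H(F_v)$ of functions in $\Ind_Q^GV$. Then $T$ is locally nilpotent on the spherical vectors of $J$.
\end{lemma}

\begin{proof}
We have $J=\Ind_{Q\cap H}^H(V\otimes\delta_Q^{1/2}\delta_{Q\cap H}^{-1/2})$. On an outer block the twisting character is $|\det|^{\pm1/2}$. On spherical vectors, $T$ acts through its Satake image in $\mathcal H_1\otimes\mathcal H_2$. Here $\mathcal H_1$ is the Hecke algebra of the given block, and $\mathcal H_2$ is that of the remaining blocks of $Q\cap H$. Since $T$ vanishes on $\mathcal Z$, this image lies in $\mathfrak n\otimes\mathcal H_2$ for every maximal ideal $\mathfrak n$ of $\mathcal H_1$ which occurs.
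\end{proof}

\begin{prop}\label{prop:MD}
Let $x$ lie in the $\Pi$-part of $H^{b_{N+1}}(S\cup U,U;\M)$ and have image zero in $H^{b_{N+1}}(S,\M)$. Then $\langle x,[W']\rangle=0$ for every $W'\in\W(\Sigma_f)$ which is spherical at $v$.
\end{prop}

\begin{proof}
Restrict the spectral sequence of the boundary \cite[Sect.~4.1]{HR} to the open set $U$. It shows that $H^\bullet(U,\M)$ is finite-dimensional, and has a finite filtration whose graded pieces are subquotients of sums of the $H^\bullet(U_P,\M)$. In particular $x$ comes from the $\Pi$-part of $H^{b_{N+1}-1}(U,\M)$.

The module $H^\bullet(\partial_P,\M)$ is parabolically induced from the cohomology of the Levi subgroup \cite[Sect.~2.6]{Ra}. By \cite{FS,JS1}, only those cuspidal supports contribute to its $\Pi$-part which distribute the $\Pi_i$ among the blocks. The set $U_P$ is a union of components of $\partial_P$. So in the limit over $K_v$, passing from $\partial_P$ to $U_P$ means restricting the induced functions to $Z_P$. The $\Pi$-part of $\varinjlim H^\bullet(U_P,\M)$ is therefore a sum of modules $J$ as in Lem.~\ref{lem:nilp}.

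It follows that $T^kx=0$ for some $k\geq1$. By invariance of the pairing,
$$0=\langle T^kx,[W']\rangle=T(\Sigma_v^\vee)^k\,\langle x,[W']\rangle .$$
Since $T(\Sigma_v^\vee)\neq0$, the proposition follows.
\end{proof}

\subsection{The zeta integral}
At a finite place $u$, let $z_u(W_u,W'_u)$ be the value at $s=\frac12$ of the local Rankin--Selberg integral divided by $L(s,\Pi_u\times\Sigma_u)$. We use rational Haar measures. This is a nonzero bilinear form, because the $L$-factor is the greatest common divisor of the integrals of standard modules \cite{JPSS}.

The integral is a Laurent series in $q_u^{1/2-s}$. Applying $\gamma$ to its coefficients gives the integral of $\g W_u$ and $\g W'_u$, as one sees by substituting $th$ for the variable $h$. The $L$-factors correspond in the same way. Hence
\begin{equation}\label{eq:z}
\gamma\big(z_u(W_u,W'_u)\big)=z_u(\g W_u,\g W'_u).
\end{equation}

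Choose factorizable $W$ and $W'$ such that $z=\prod_uz_u(W_u,W'_u)$ is nonzero. At $v$ take $W'_v$ spherical and $W_v=T^kW_v^0$, with $W_v^0$ spherical and $k$ large. This is allowed because $T(\Sigma_v^\vee)\ne0$. Take $K$ fixing $W$. Let $\omega,\omega'$ be the Eisenstein differential forms representing $[W],[W']$, and let $\varphi$ be any of the automorphic forms which are the components of $\omega$.

The constant terms of an Eisenstein series from $I(\Pi)$ have the cuspidal supports met in the proof of Prop.~\ref{prop:MD}. The Hecke algebra of each block acts on them through a fixed finite-dimensional quotient. So Lem.~\ref{lem:nilp} shows that, for $k$ large,
\begin{equation}\label{eq:ct}
\varphi_Q(g)=0\quad\text{whenever $Q$ is adapted and }g_v\in Q(F_v)H(F_v)K_v .
\end{equation}
This has two consequences.

First, $\varphi$ and its derivatives decrease rapidly near every point of $U$ \cite[I.2.10]{MW2}. Along the Borel--Serre boundary, the sheaves of rapidly decreasing forms resolve the extension of $\M$ by zero \cite{Bo}. So $\omega$ defines a class $\widetilde{[W]}$ in the $\Pi$-part of $H^{b_{N+1}}(S\cup U,U;\M)$, and this class lifts $[W]$. More precisely, $\omega=\omega_0+d\eta$, where $\omega_0$ vanishes near $U$ and $\eta$ decreases rapidly near $U$. Both $\omega$ and $\eta$ decrease rapidly on $\mathcal X$, and $\omega'$ has moderate growth. Stokes's theorem gives
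$$\langle\widetilde{[W]},[W']\rangle=\mathrm{vol}(K')\int_{\mathcal X}\omega\wedge\omega'.$$

Second, consider the Fourier expansion of $\varphi$ along the mirabolic subgroup, at a point of $H(\A_F)$. Each degenerate term is an integral of a constant term $\varphi_Q$ over points of $Q(\A_F)H(\A_F)$, with $Q$ standard and maximal. Such $Q$ are adapted, so these terms vanish by \eqref{eq:ct}. Thus $\varphi|_H$ has the same Whittaker expansion as a cusp form. For each component $\varphi'$ of $\omega'$, the integral of $\varphi\varphi'|\det|^{s-1/2}$ over $H(F)\backslash H(\A_F)$ is entire in $s$. For large $\mathrm{Re}(s)$ it unfolds to the product of the local Rankin--Selberg integrals.

Together these give
\begin{equation}\label{eq:pair}
\langle\widetilde{[W]},[W']\rangle=c_\infty\,z\,L(0,\pi\times\pi'),
\end{equation}
where $c_\infty$ depends only on the types. Up to a measure constant, $c_\infty$ is the product of the archimedean $L$-values and the archimedean modular symbols. The former are finite and nonzero since the pair is critical. For the latter we use the main theorem of \cite{JLS}: for irreducible generic cohomological representations of $\GL_{N+1}(\C)\times\GL_N(\C)$, not necessarily tempered, whose coefficient systems have a nonzero invariant form, the modular symbol in the bottom degrees is nonzero. So $c_\infty\neq0$.

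\subsection{Proof of Thm.~\ref{thm:symbol}}
Conjugating the values of $T$ by $\gamma$ gives an operator with the same properties for $\g\pi,\g\pi'$. So for $k$ large, \eqref{eq:pair} also holds for $\g W$ and $\g W'$, with $z$ replaced by $\gamma(z)$ by \eqref{eq:z}. By \eqref{eq:e}, the classes $\gamma\widetilde{[W]}$ and $e_1(\pi)\widetilde{[\g W]}$ have the same image in the cohomology of $S$. Both lie in the $\g\Pi$-part. Prop.~\ref{prop:MD} gives
$$\langle\gamma\widetilde{[W]},\gamma[W']\rangle=e_1(\pi)\,e_2(\pi')\,\langle\widetilde{[\g W]},[\g W']\rangle .$$
The left side is $\gamma\langle\widetilde{[W]},[W']\rangle$, up to a constant depending only on the types. Insert \eqref{eq:pair} on both sides and cancel $\gamma(z)$. \qed

\section{\bf The main theorems on special values}\label{sec:main}

\subsection{Motives and periods}
Our motives are direct sums of pure motives for absolute Hodge cycles. They are obtained from the $M(f)$ and $M(\chi)$ by tensor operations, base change and restriction of scalars. Their $\ell$-adic realizations are compatible, have the expected weights, and are Hodge--Tate with the expected Hodge--Tate numbers. We write $\chi$ for $M(\chi)$.

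The coefficient field $E\subset\C$ is assumed to contain all conjugates of $F$, and is enlarged when necessary. This does not affect the truth of Deligne's conjecture. A motive is \emph{automorphic} if it corresponds at all places to an ordered representation. The terms of Sect.~\ref{ss:types} apply to motives through their Hodge types. A motive is \emph{monomial} if it is a sum of restrictions of scalars of characters.

For a motive $X$ over $F$ which is critical at $0$, write $c^+(X)$ for $c^+(\Res_{F/\Q}X)$. Let $R(X)$ and $R^\gamma(X)$ be the components of $L(0,X)/c^+(X)\in E\otimes\C$ at the inclusion $E\subset\C$ and at $\gamma|_E$. We say that $X$ \emph{has defect} $d\in\C^\times$ if
$$\gamma(R(X))=d\cdot R^\gamma(X).$$
Deligne's conjecture says that $X$ has defect $1$ for every $\gamma$. If the two $L$-values are nonzero, there is a unique defect, denoted $\delta(X)$. It is multiplicative in direct sums and is unchanged by restriction of scalars.

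Kufner's theorem \cite{Ku} states that Deligne's conjecture holds for every critical algebraic Hecke character of every number field. Thus \emph{every critical monomial motive has defect $1$}.

The next lemma is a form of a computation of Yoshida \cite{Yo}. Let $M$ be pure or ordered, and fix an embedding of $E$ in $\C$. At an infinite place $u=\{\tau,\bar\tau\}$, let $V=\bigoplus V^{p,q}$ be the complexified Betti realization at $\tau$, and put $h^{p,q}=\dim V^{p,q}$. The comparison isomorphisms at $\tau$ and $\bar\tau$ give $V$ two de Rham $E$-structures, with filtrations $\mathcal F$ and $\bar{\mathcal F}$. Each nonzero $V^{p,q}$ maps isomorphically onto $\mathrm{gr}^p_{\mathcal F}$ and onto $\mathrm{gr}^q_{\bar{\mathcal F}}$.

Choose bases of the $V^{p,q}$ which are rational in $\mathrm{gr}^p_{\mathcal F}$, and call their union the Hodge basis. Let $Q_u^{p,q}(M)$ be the determinant of the basis of $V^{p,q}$ with respect to a rational basis of $\mathrm{gr}^q_{\bar{\mathcal F}}$. Let $D_u(M)$ be the determinant of a Betti basis with respect to the Hodge basis. Note that $D_u(M)$ and $\prod_{p,q}Q_u^{p,q}(M)$ are the corresponding invariants of $\det M$.

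\begin{lemma}\label{lem:period}
Let each of $M,M'$ be pure or ordered, of ranks $n,n'$, with $M\otimes M'$ critical. Then
$$c^+(M\otimes M')=\pm\prod_uD_u(M)^{n'}D_u(M')^{n}\prod_{q+q'<0}Q_u^{p,q}(M)^{h^{p',q'}(M')}\,Q_u^{p',q'}(M')^{h^{p,q}(M)} .$$
The sign depends only on the types and on the embedding of $E$.
\end{lemma}

\begin{proof}
Use tensor products of the Betti bases, and of de Rham bases adapted to the filtrations. Up to a reordering of basis vectors, $c^+$ is the product over $u$ of the determinants of
$$V\otimes V'\to(V\otimes V')/\mathcal F^0\oplus(V\otimes V')/\bar{\mathcal F}^0 .$$
Changing to the Hodge bases in the source gives the factors $D_u$. By criticality, the map is then the direct sum of its parts on $p+p'<0$ and on $q+q'<0$. The first part is unipotent. The second is block triangular, and its diagonal blocks give the factors $Q_u$.
\end{proof}

\begin{prop}\label{prop:sep}
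Let $M,M'$ be interlacing automorphic motives. Then $M\otimes M'$ has defect $C'\alpha(M)\beta(M')$. Here $\alpha(M)\in\C^\times$ depends only on $M$, $\beta(M')\in\C^\times$ only on $M'$, and $C'\in\C^\times$ only on the two types.
\end{prop}

\begin{proof}
For an interlacing pair, $q_i+q'_j<0$ holds exactly when $i+j\le N+1$. So by Lem.~\ref{lem:period}, $c^+(M\otimes M')$ is a function of $M$, times a function of $M'$, times a sign depending on the types. By Thm.~\ref{thm:symbol}, it remains to check $(*)$.

It is enough to find an unramified $v$ at which neither $1$ nor $q_v^{-1}$ is a Frobenius eigenvalue on $X=M\otimes M'$. Only the parts $X_0$ and $X_{-2}$ of weights $0$ and $-2$ can have these eigenvalues. Put $X'=X_0\oplus X_{-2}(-1)$. This motive has weight $0$, and by criticality it has no Hodge type $(0,0)$. So none of its Hodge--Tate numbers is zero.

Suppose that almost all Frobenius elements had the eigenvalue $1$ on an $\ell$-adic realization of $X'$. By Chebotarev's theorem, so would every element of the Galois image. The determinant would then vanish on the Lie algebra of this image. But the Sen operator lies in that Lie algebra after extension of scalars \cite{Se}, and it is invertible. This is a contradiction.
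\end{proof}

\subsection{Deligne's conjecture for a tensor product}
To treat central points we need a non-vanishing statement for characters.

\begin{lemma}\label{lem:nv}
Let $\chi_1,\dots,\chi_k$ be critical characters of $F$. There is a finite order character $\varepsilon$ with $L(0,\chi_i\varepsilon)\ne0$ for all $i$.
\end{lemma}

\begin{proof}
By \eqref{eq:nonzero} we may assume that every $\chi_i$ has weight $-1$. Let $\mathfrak f\neq(1)$ be a common modulus. Let $\ell$ be a prime which is prime to $\mathfrak f$ and splits completely in $F$, so that every CM type is ordinary at $\ell$. Let $\mathcal G$ be the ray class group of conductor $\ell^\infty\mathfrak f$, and let $\Gamma\simeq\Z_\ell^d$ be its quotient by its torsion subgroup.

The interpolation theorem of \cite{KS} gives a bounded measure $\mu_i$ on $\mathcal G$ with the following property. Let $\eta$ be a critical character of conductor dividing $\ell^\infty\mathfrak f$, with the same CM type as $\chi_i$. Then $\int\eta\,d\mu_i$ is $L(0,\eta)$ times a product of periods, Gamma values, Gauss sums and Euler factors. This product is nonzero if $\eta$ has weight at most $-3$.

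Let $\nu_i$ be the image of $\chi_i\mu_i$ on $\Gamma$. If $e\ge2$ kills the torsion of $\mathcal G$, then $\chi_i^e$ factors through $\Gamma$. The character $\chi_i^{e+1}$ is critical of weight at most $-3$, so $\int\chi_i^e\,d\nu_i\ne0$ by \eqref{eq:nonzero}. Thus $\nu_i\ne0$. The measures on $\Gamma$ form an integral domain, so the convolution of the $\nu_i$ is nonzero. It therefore has nonzero integral against some finite order character $\varepsilon$, and this $\varepsilon$ has the required property.
\end{proof}

Call a pure motive $M$ over $F$ \emph{good} if Deligne's conjecture holds for $M\otimes\chi$ for every character $\chi$ such that $M\otimes\chi$ is critical and non-central. A twist of a good motive by a character is good.

\begin{prop}\label{prop:product}
Let $M,M'$ be wide automorphic motives with $M\otimes M'$ critical.
\begin{enumerate}
\item[(a)] If $M$ and $M'$ are good, then Deligne's conjecture holds for $M\otimes M'$.
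\item[(b)] If $M'$ is monomial and the pair is non-central, then $\delta(M\otimes M')$ depends on $M'$ only through its type.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A,B,M^\natural,M'^\natural$ be given by Lem.~\ref{lem:comb}. Let $M_0,M_0'$ be sums of characters with the types of $M,M'$.

(a) By Lem.~\ref{lem:nv} we may twist $M_0'$, $M'^\natural$ and $M^\natural$ so that the $L$-values of $M_0\otimes M_0'$, $A\otimes M'^\natural$ and $M^\natural\otimes B$ are nonzero. Consider
$$(M\oplus A)\otimes(M'^\natural\oplus B)\quad\text{and}\quad(M_0\oplus A)\otimes(M'^\natural\oplus B).$$
Each is a sum of characters and of non-central twists of $M$. So both have nonzero $L$-value and defect $1$. Prop.~\ref{prop:sep} gives $\alpha(M\oplus A)=\alpha(M_0\oplus A)$. Using $M^\natural$ in the same way, we get $\beta(M'\oplus B)=\beta(M_0'\oplus B)$.

The monomial motive $(M_0\oplus A)\otimes(M_0'\oplus B)$ has nonzero $L$-value and defect $1$. Hence $C'\alpha(M_0\oplus A)\beta(M_0'\oplus B)=1$. By Prop.~\ref{prop:sep} again, $(M\oplus A)\otimes(M'\oplus B)$ has defect $1$. Its summands $M\otimes B$, $A\otimes M'$ and $A\otimes B$ are non-central and have defect $1$. Dividing by their contributions proves (a).

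(b) Let $M''$ be another automorphic monomial motive with the type of $M'$. Apply Prop.~\ref{prop:sep} to the four products of $M\oplus A$ or $M_0\oplus A$ with $M'\oplus B$ or $M''\oplus B$. All the $L$-values are nonzero. In the cross-ratio of the four defects, the terms involving $A$ or $B$ cancel. What remains is
$$\delta(M\otimes M')\,\delta(M_0\otimes M'')=\delta(M\otimes M'')\,\delta(M_0\otimes M').$$
The two motives involving $M_0$ are monomial, so their defects are $1$.
\end{proof}

\subsection{Change of the base field}
Let $f$ be a newform of weight $k\ge3$, and put $M=M(f)$. This motive is wide. By \cite{Di}, $f$ has a base change to every totally real field. By \cite{AC}, $M$ is then automorphic over every cyclic tower over a CM field.

\begin{prop}\label{prop:good}
The motive $M$ is good over every cyclic tower $F$ over a CM field.
\end{prop}

\begin{proof}
Deligne's conjecture is compatible with the functional equation \cite[Sect.~5]{De}, because the determinants of the motives involved are motives of characters. Since the dual of $M$ is a twist of $M$, we may assume that $0$ lies to the right of the centre. Fix such a weight for the twisting characters. A type $t$ of this weight is determined by the integers $t(\tau)=p(\tau)$, for $\tau$ in a CM type. By Prop.~\ref{prop:product}(b), $\delta(M\otimes\chi)$ depends only on the type $t$ of $\chi$. Denote it by $\delta(t)$.

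\smallskip
\emph{Step 1: $F=\Q(i)$.} This case is classical. If $p=q$, we may take $\chi$ to be a power of the norm. The assertion is then the conjecture for $f$ and for its quadratic twist \cite[Sect.~7]{De}. If $p\ne q$, then $L(s,M\otimes\chi)$ is a shift of the Rankin convolution of $f$ with the theta series of $\chi$. The conjecture for it is Shimura's theorem \cite{Sh1}; see \cite{Bl2}. The period involves the theta series only through its determinant and its periods $c^\pm$. These agree for Scholl's motive and for $\Res_{F/\Q}\chi$, since both satisfy the conjecture for all Dirichlet twists.

\smallskip
\emph{Step 2: $F$ is a CM field containing $\Q(i)$.} Use the CM type consisting of the embeddings which fix $i$. Criticality says that every $t(\tau)$ lies in a certain subset of $\Z$. This subset is independent of $\tau$ and contains all large integers. Call $t$ \emph{spread} if the $t(\tau)$ differ pairwise by at least $2$.

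Suppose first that $\chi$ has spread type. Then $N=\Res_{F/\Q(i)}\chi$ is wide. Let $N_0$ be a sum of characters of $\Q(i)$ of the same type. Let $\tilde F$ be the Galois closure of $F$, which is a CM field. By Brauer's theorem, $1=\sum n_j\Ind_{F_j}^{\Q(i)}\varepsilon_j$, where $\Gal(\tilde F/F_j)$ is nilpotent and $\varepsilon_j$ is a one-dimensional character of it. Every field between $F_j$ and $\tilde F$ is a cyclic tower over $F_j$. So $N$ is automorphic over $F_j$, by Mackey's formula and automorphic induction \cite{AC}. Applying Prop.~\ref{prop:product}(b) over each $F_j$, we get
$$\delta(M\otimes N)=\prod_j\delta\big((M\otimes N)_{F_j}\otimes\varepsilon_j\big)^{n_j}=\prod_j\delta\big((M\otimes N_0)_{F_j}\otimes\varepsilon_j\big)^{n_j}=\delta(M\otimes N_0).$$
The right side is $1$ by Step 1. So $\delta(t)=1$ for spread $t$.

Now let $t$ be arbitrary. Choose a spread type $s$ whose coordinates all exceed those of $t$ by at least $2$. Exchange the coordinates of $t$ and $s$ at one embedding, and call the results $t'$ and $s'$. (Such exchanges are used by Lin \cite{Li} to factor automorphic periods.) Sums of two characters of types $t,s$ and of types $t',s'$ are wide, and have the same type. By Prop.~\ref{prop:product}(b),
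$$\delta(t)\delta(s)=\delta(t')\delta(s').$$
Both $s$ and $s'$ are spread, so $\delta(t)=\delta(t')$. Repeat this at each embedding in turn, with a new $s$ each time. We arrive at a spread type, so $\delta(t)=1$.

\smallskip
\emph{Step 3: $F$ is a CM field not containing $i$.} Fix a CM type $\Phi$, and let $s$ be constant and very large on $\Phi$. Choose a character $\chi'$ of $F(i)$ whose coordinates at the two embeddings above $\tau\in\Phi$ are $t(\tau)$ and $s(\tau)$. Then $\Res_{F(i)/F}\chi'$ is wide, monomial and automorphic. Prop.~\ref{prop:product}(b) and Step 2 give $\delta(t)\delta(s)=1$. It remains to prove that $\delta(s)=1$.

Let $\mathbf f$ be the base change of $f$ to the maximal totally real subfield $F^+$. Choose a character $\xi$ of $F$, of type $(k-1,0)$ on $\Phi$, whose theta series $\mathbf f_0$ has the same central character as $\mathbf f$. This is possible, because a finite order character of $F^+$ which is trivial at infinity extends to a finite order character of $F$. Put $M_0=\xi\oplus\xi^c$, where $c$ generates $\Gal(F/F^+)$. Then $M_0$ has the type and the determinant of $M$.

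Let $\chi_s$ have type $s$. Its theta series $\theta$ has parallel weight greater than $k$. The values $L(0,M\otimes\chi_s)$ and $L(0,M_0\otimes\chi_s)$ are critical values, at the same point, of the convolutions of $\theta$ with $\mathbf f$ and with $\mathbf f_0$. By \cite[Thm.~4.2]{Sh2}, such a value becomes $\gamma$-equivariant after division by a period which depends only on $\theta$, on the point, and on the weight and central character of the form of lower weight. So the quotient of the two values is $\gamma$-equivariant.

On the motivic side, at each place the inequality $q+q'<0$ in Lem.~\ref{lem:period} holds for both Hodge types of $M$ or for neither. So $c^+(M\otimes\chi_s)$ depends only on $\det M$ and the type, and it equals $c^+(M_0\otimes\chi_s)$. Hence $\delta(s)=\delta(M_0\otimes\chi_s)=1$.

\smallskip
\emph{Step 4: the general case.} Composing the given tower with $F_1$ shows that $F$ is a cyclic tower over $F_1$. Let $F''/F'$ be one of its steps, and assume that $M$ is good over $F'$. Both fields have $F_1$ as their largest CM subfield. So every character of $F''$ has the type of $\chi\circ N_{F''/F'}$ for some character $\chi$ of $F'$. Finally,
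$$\delta\big(M_{F''}\otimes\chi\circ N_{F''/F'}\big)=\prod_\omega\delta(M_{F'}\otimes\chi\omega)=1,$$
where $\omega$ runs over the characters of $\Gal(F''/F')$.
\end{proof}

\subsection{Proof of Theorem A}
The critical integer $m$ can be absorbed into $\chi$, so we take $m=0$.

(i) Put $M_a=\Sym^aM(f)$. It is wide. It is automorphic over every totally real field, by \cite{Di} and the automorphy of the symmetric powers of regular Hilbert modular forms \cite{NT}. (For CM forms, use automorphic induction.) So it is automorphic over $F$.

We show by induction that $M_a$ is good over $F$. For $a=0$ this is Kufner's theorem, and for $a=1$ it is Prop.~\ref{prop:good}. Let $a\ge2$, and let $\eta$ be a character with $M_a\otimes\eta$ critical and non-central. We have
$$M_{a-1}\otimes(M_1\otimes\eta)=(M_a\otimes\eta)\oplus(M_{a-2}\otimes\det M_1\otimes\eta).$$
Every Hodge type of the second summand occurs in the first, so the left side is critical. It has defect $1$ by Prop.~\ref{prop:product}(a). The second summand has nonzero $L$-value, and it has defect $1$ by induction. So the first summand has defect $1$, and $M_a$ is good.

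The same applies to $g$. Now apply Prop.~\ref{prop:product}(a) to $\Sym^aM(f)$ and $\Sym^bM(g)\otimes\chi$.

(ii) Suppose first that $Y$ and $Y'$ are good over every cyclic tower over a CM field. The newforms occurring in $Y$ have distinct weights, since $Y$ is wide. So its $\ell$-adic realizations are irreducible on every open subgroup. They are also regular, essentially self-dual and totally odd. The same holds for $Y'$.

By \cite[Thm.~5.4.1]{BLGGT}, $Y$ and $Y'$ become automorphic over a totally real Galois extension $R$ of $F_1^+$. By solvable descent they are automorphic over $R^J$ for every solvable subgroup $J$ of $\Gal(R/F_1^+)$. Apply Brauer's theorem to $\Gal(FR/F)$, viewed as a subgroup of $\Gal(R/F_1^+)$. This gives $1=\sum n_j\Ind_{F_j}^F\varepsilon_j$, with $F_j=FR^{J_j}$ and $J_j$ nilpotent. Each $F_j$ is a cyclic tower over the CM field $F_1R^{J_j}$, so $Y$ and $Y'$ are automorphic and good over it. By Prop.~\ref{prop:product}(a) and \eqref{eq:nonzero},
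$$\delta(Y\otimes Y'\otimes\chi)=\prod_j\delta\big((Y\otimes Y'\otimes\chi)_{F_j}\otimes\varepsilon_j\big)^{n_j}=1 .$$

It remains to see that $Y$ and $Y'$ are good. For a single symmetric power this was shown in (i). If there are several factors, write $Y$ as a product of two shorter tensor products. Both are wide, and both are good by induction. The argument just given then shows that $Y$ is good. The same applies to $Y'$. \qed

\subsection{Proof of Theorem B}
Again take $m=0$. Let $(\pi,\pi')$ be any critical pair of wide representations, not necessarily cuspidal, with $w+w'\notin\{0,-2\}$. Take $A$ and $B$ from Lem.~\ref{lem:comb}. We first arrange $(*)$ for $\pi\boxplus A$ and $\pi'\boxplus B$.

Fix an unramified place $v$. Twist the characters in $A$ and $B$, one after another, by finite order characters whose values at $v$ have large order. We can then assume that no relation $xx'\in\{1,q_v^{-1}\}$ between Satake parameters of the two sides involves $A$ or $B$. A failure of $(*)$ would now be a containment of the parameters of a constituent $\pi_i$ of $\pi$, or of $q_v$ times them, in those of $\pi'^\vee$.

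The product of the parameters of $\pi_i$ has absolute value $q_v^{n_iw/2}$. Each parameter of $\pi'^\vee$ has absolute value strictly between $q_v^{(-w'-1)/2}$ and $q_v^{(-w'+1)/2}$ \cite{JS1}. So a containment would force $|w+w'|<1$ or $|w+w'+2|<1$. Both are excluded, so Thm.~\ref{thm:symbol} applies.

(i) By \eqref{eq:nonzero}, a zero can occur only if $w+w'=-1$. In Thm.~\ref{thm:symbol}, the factors involving $A$ or $B$ are nonzero on both sides. This proves (i).

(ii) Now $w+w'\notin\{0,-1,-2\}$. Put
$$\lambda(\pi,\pi')=\gamma\big(L(0,\pi\times\pi')\big)\big/L(0,\g\pi\times\g\pi').$$
Let $\pi_1,\pi_2$ have the type of $\pi$, and let $\pi_1',\pi_2'$ have the type of $\pi'$. One choice of $A$ and $B$ works for all four pairs, and Thm.~\ref{thm:symbol} gives
\begin{equation}\label{eq:cross}
\lambda(\pi_1,\pi_1')\,\lambda(\pi_2,\pi_2')=\lambda(\pi_1,\pi_2')\,\lambda(\pi_2,\pi_1').
\end{equation}
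Let $\pi_0,\pi_0'$ be sums of characters with the types of $\pi,\pi'$, and let $\varepsilon$ have finite order. Use \eqref{eq:cross} twice, moving $\varepsilon$ from one factor to the other in between:
$$\frac{\lambda(\pi,\pi'\varepsilon)}{\lambda(\pi,\pi')}=\frac{\lambda(\pi_0,\pi'\varepsilon)}{\lambda(\pi_0,\pi')}=\frac{\lambda(\pi_0\varepsilon,\pi')}{\lambda(\pi_0,\pi')}=\frac{\lambda(\pi_0\varepsilon,\pi_0')}{\lambda(\pi_0,\pi_0')} .$$
So $\kappa_F=\lambda(\pi,\pi'\varepsilon)/\lambda(\pi_0,\pi_0'\varepsilon)$ does not depend on $\varepsilon$.

The same argument applies after base change to any cyclic tower $F'$ over $F$, and defines $\kappa_{F'}$. For a cyclic step $F''/F'$, factoring the $L$-functions gives $\kappa_{F''}=\kappa_{F'}^{[F'':F']}$. Thus the quotient of the $\lambda$'s for the twists by $\rho$ is $\kappa_F^d$. For the twists by $1^{d-1}\oplus\det\rho$ it is also $\kappa_F^d$.

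It therefore suffices to prove (ii) for $\pi_0,\pi_0'$, and hence for a single character $\chi$ in place of $\pi\times\pi'$. The motives $\chi\otimes\rho$ and $\chi\otimes(1^{d-1}\oplus\det\rho)$ are monomial, so both have defect $1$. They have the same period by Lem.~\ref{lem:period}. \qed

\subsection{An example}
Let $F=\Q(2^{1/3},\zeta_3)$, which is not a CM field. Let $\chi$ be any finite order Hecke character of $F$. Let $\Delta$ be the normalized cusp form of weight $12$ and level one, and put $\langle\Delta,\Delta\rangle=\int|\Delta|^2y^{10}\,dx\,dy$ over a fundamental domain. The critical integers of $\Sym^5\Delta\otimes\chi$ over $F$ are $23\le m\le33$. Deligne's formulas for the periods of symmetric powers \cite[Prop.~7.7]{De}, together with Theorem A, give
$$L\big(m,\Sym^5\Delta\otimes\Ind_F^\Q\chi\big)\in\bar\Q\cdot(2\pi)^{18(m-11)}\,\langle\Delta,\Delta\rangle^{27}.$$
This Euler product has degree $36$ over $\Q$, and each of its Hodge types occurs six times.

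\end{document}
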